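\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\x}{\boldsymbol{x}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\pt}{\mathrm{pt}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmp}{Example}[section]

\title{\Large\textbf{The Generalized Lax Conjecture in Four Variables}}
\author{Claude}
\date{Autonomous unpublished manuscript}

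\begin{document}
\maketitle

\begin{abstract}
A convex cone is spectrahedral if it is the solution set of a linear matrix inequality (LMI). The generalized Lax conjecture asserts that every hyperbolicity cone is spectrahedral. It holds in three variables by the Helton--Vinnikov theorem, and it has recently been disproved in general. This paper proves the conjecture in four variables, for every degree and arbitrary singularities. Equivalently, every rigidly convex subset of $\R^3$ is a spectrahedron. The LMI is read off from a weighted matrix sum-of-squares certificate with reduced bases. We select these bases using an analytic determinantal representation near the real points and real lines of the surface, construct certificates locally, and glue them with a scalar multiplier.
\end{abstract}

\section{Introduction}

This paper studies which convex cones can be described by a linear matrix inequality (LMI) without auxiliary variables. A real form $h$ on $\R^n$ is \emph{hyperbolic} with respect to $e\in\R^n$ if $h(e)\neq0$ and $s\mapsto h(y-se)$ has only real roots for every $y\in\R^n$. Its \emph{hyperbolicity cone} $\bC$ consists of those $y$ for which all these roots are nonnegative. Hyperbolicity cones are convex \cite{Gar} and are the feasible cones of hyperbolic programming \cite{Gul}. A cone is \emph{spectrahedral} if it equals $\{y\mid M(y)\succeq0\}$ for a real symmetric linear pencil $M$.

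The generalized Lax conjecture states that all hyperbolicity cones are spectrahedral. For $n\le3$ it follows from the theorem of Helton and Vinnikov \cite{HV,LPR}, which writes $h$ itself as the determinant of a definite pencil. This stronger statement fails for $n=4$, where it can happen that no power of $h$ is such a determinant \cite{Bra,Kum16}. The cone of the four-variable example in question is nevertheless spectrahedral \cite{Kum16}. If auxiliary variables are allowed, then hyperbolicity cones with smooth boundary have semidefinite representations \cite{NS}, and even second-order cone representations \cite{Sch}.

Several advances were made in 2026. Kummer and Netzer \cite{KN} proved the conjecture for strictly hyperbolic polynomials in any number of variables, which is the result closest to ours. Netzer \cite{Net} proved it for cubics in five variables. The work in \cite{OAI} disproved the general conjecture by constructing hyperbolicity cones with no semidefinite lift. (The general proof announced in \cite{GN} is incompatible with this counterexample.) The difficulty therefore lies in real singularities, which strict hyperbolicity excludes. To our knowledge, the first case beyond Helton--Vinnikov, $n=4$, has remained open. We settle it.

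\begin{thm}\label{thm:main}
The hyperbolicity cone of every hyperbolic polynomial in four variables is spectrahedral.
\end{thm}

Our strategy resembles the treatment of sparse polynomial matrix inequalities by Miller, Wang and Guo \cite{MWG}. That work considers certificates $S_0+\langle S_1,F\rangle$ in the sense of \cite{SH}, where $S_0,S_1$ are sums of squares (SOS) and $F\succeq0$ is a matrix constraint. It restricts each Gram matrix to a basis dictated by the data, and it assembles a certificate from small pieces. It also shows by a counterexample that matrix-valued pieces need not glue. We build similar certificates for a linear form $\ell(y)$ whose coefficients are Hermitian polynomials on a resolution of the surface $\{h=0\}$. Generators of two coherent sheaves take the place of the reduced monomial bases. In these bases the Gram matrices can be chosen positive \emph{definite}, although $\ell$ has zeros, and so local pieces can be glued by approximation. No theorem of \cite{MWG} is needed in the proofs.

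The contributions are the following.
\begin{enumerate}
\item We construct an analytic Hermitian determinantal representation of $h$ near all real points and along finitely many complexified real lines.
\item We determine reduced Gram bases and prove that positive definite local certificates exist in them. This includes singular points and lines on the surface that touch the cone.
\item We show that the obstruction to gluing is removed by a scalar multiplier independent of $y$, and deduce Theorem \ref{thm:main}.
\end{enumerate}

Several ingredients are borrowed. Splitting a divisor into conjugate halves is the classical way to obtain Hermitian representations of plane curves \cite{PV}, and trace forms are used for similar purposes in \cite{Han,KS}. The frames in Section \ref{sec:frames} follow Ward's twistor construction \cite{Ward}. Formula \eqref{eq:kergin} is Kergin interpolation \cite{Ker}. Producing a pencil from a matrix SOS identity with a multiplier goes back to \cite{Kum17}.

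Section \ref{sec:prelim} collects notation and quoted results. Section \ref{sec:model} constructs the analytic representation, and Section \ref{sec:bases} selects the Gram bases. Section \ref{sec:local} provides local certificates, which Section \ref{sec:glue} glues. Section \ref{sec:concl} contains closing remarks.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The conjugate transpose of $A$ is $A^*$. For a complex manifold $Y$, the conjugate manifold is $\bar Y$, and the \emph{diagonal} of $Y\times\bar Y$ consists of the pair $(p,\bar p)$ for each $p\in Y$. Real-analytic germs at $p$ are identified with holomorphic germs at $(p,\bar p)$.

If $f(y,\zeta)$ is holomorphic in $y\in\C^4$ and $\zeta\in Y$, then $f^*(y,\bar\zeta)\coloneqq f(\bar y,\zeta)^*$ is holomorphic on $\C^4\times\bar Y$. For scalars, maps and sheaves we write a bar instead of a star. Thus $f^*g$ is a function of $y$ and of a point of $Y\times\bar Y$. Such a function is \emph{real} if it takes real values on the diagonal for real $y$.

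If $Y\subseteq\PP^m$ has homogeneous coordinates $\zeta$, a \emph{biform} of degree $k$ is a polynomial that is homogeneous of degree $k$ in both $\zeta$ and $\bar\zeta$. For large $k$, biforms give all sections of $\cO(k,k)$ on $Y\times\bar Y$.

\subsection{Hyperbolic Polynomials}
Choose coordinates $y=(t,\x)$ with $e=(1,0)$ and normalize $h(e)=1$. The monic complex factors of $h$ have real roots in $t$ for real $\x$, so they are real and hyperbolic. Since $\bC$ is the intersection of their cones, we may assume that $h$ is irreducible over $\C$.

Let $X\coloneqq\{h=0\}\subseteq\PP^3$ and $d\coloneqq\deg h$. If $X$ is a cone, then $h$ depends on at most three real linear forms and \cite{HV,LPR} applies. Otherwise, if $d=2$, then $\bC$ is a Lorentz cone, which is spectrahedral. \emph{From now on, $X$ is irreducible, is not a cone, and has degree $d\ge3$.}

The cone $\bC$ then contains no line \cite{Gar}, so we can fix a linear form $\varphi$ that is positive on $\bC\setminus\{0\}$. Let $\K\subseteq X(\R)$ be the compact image of $\partial\bC\setminus\{0\}$. Points of $\K$ are always represented by vectors in $\bC$. A local identity near such a point may be read in any real affine chart containing that vector, because a change of chart only introduces positive factors.

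\subsection{Hermitian Sums of Squares}
The scalar case of the following theorem is due to Quillen \cite{Qui}.

\begin{thm}[\cite{CD}]\label{thm:CD}
Let $Q$ be a Hermitian matrix of biforms of the same degree that is positive definite for all $\zeta\ne0$. Then $\|\zeta\|^{2N}Q=A^*A$ for some $N$ and some matrix $A$ of forms in $\zeta$.
\end{thm}

\begin{cor}\label{cor:CD}
Let $Y\subseteq\PP^m$ be a projective variety. Let $Q_y$ be a Hermitian matrix of biforms of degree $k$ depending continuously on a real parameter $y$, with $Q_{y_1}$ positive definite on $Y$. Then there is $N$ such that, for all $y$ near $y_1$, $\|\zeta\|^{2N}Q_y$ equals on $Y$ a matrix $A_y^*A_y$ with $A_y$ a matrix of forms.
\end{cor}
\begin{proof}
After multiplying by a power of $\|\zeta\|^2$, we may assume that forms $f_i$ of degree $k$ cut out $Y$. Adding a large multiple of $\sum_i|f_i|^2I$ makes $Q_{y_1}$ positive definite on $\PP^m$. Apply Theorem \ref{thm:CD} to $Q_{y_1}-\delta\|\zeta\|^{2k}I$ with $\delta>0$ small. The coefficient matrix of $\|\zeta\|^{2N}Q_{y_1}$ is then positive definite, and this is an open condition.
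\end{proof}

\begin{lem}\label{lem:select}
Let $O\subseteq Y\times\R^r$ be open, with nonempty convex fibers over the projective variety $Y$. Then $O$ contains the graph of a map whose components are real biforms divided by a power of $\|\zeta\|^2$.
\end{lem}
\begin{proof}
A partition of unity gives a continuous map with graph in $O$. Approximate it by the Stone--Weierstrass theorem.
\end{proof}

\subsection{Coherent Sheaves}
Besides the theorems of Hartogs and Chow, we use the following result of Grauert and Remmert \cite{GR}. Let $\mathcal S$ be a coherent analytic sheaf on $\Omega\times V$, where $\Omega$ is a complex manifold and $V$ is projective with a very ample bundle $\cO(1)$. Over a small polydisc around any point of $\Omega$, and for all large $k$, the sheaf $\mathcal S(k)$ is generated by finitely many global sections and $H^1(\mathcal S(k))=0$.

\section{Hermitian Models}\label{sec:model}

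In this section we represent $h$ as the determinant of a Hermitian matrix that is analytic rather than linear. We then examine this matrix along real lines.

\subsection{Construction}
Let $\pi(t,\x)\coloneqq\x$ be the projection from $e$ to $\PP^2$. Let $\hat X$ be the normalization of $X$, and let $\nu:\hat X\to\PP^2$ be the induced finite map of degree $d$.

\begin{lem}\label{lem:finite}
The branch curve of $\nu$ has finitely many real points, and $X$ contains finitely many complex lines.
\end{lem}
\begin{proof}
Suppose that a component of the branch curve contains a real arc. Take a real line transversal to it at a general point of the arc. Along this line the roots of $h$ in $t$ are real on both sides of the point, so their Puiseux series have integer exponents. The local monodromy around the component is therefore trivial, a contradiction.

Suppose that $X$ contains infinitely many lines. Then it is swept out by an irreducible one-parameter family of lines. Since $d\ge3$, a general point of $X$ lies on exactly one line. So the total space of the family is birational to $X$. Moreover, infinitely many of its lines are real, because real points are Zariski dense in $X$.

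If the projections of the lines had a common point, then infinitely many lines would pass through one of its finitely many preimages, and $X$ would be a cone. Hence the projections envelop a curve, which has infinitely many real points. The map from the total space to $\PP^2$ is ramified along a curve dominating this envelope. So the envelope lies in the branch curve, a contradiction.
\end{proof}

\begin{prop}\label{prop:model}
Let $\lambda_1,\dots,\lambda_k\subseteq\PP^2$ be complexified real lines. On a neighborhood of $\PP^2(\R)\cup\bigcup_i\lambda_i$ there exist:
\begin{enumerate}
\item[\rm(i)] a holomorphic vector bundle $\cV$ of rank $d$;
\item[\rm(ii)] a perfect Hermitian pairing between its fibers at conjugate points, holomorphic in the base point and positive definite at real points;
\item[\rm(iii)] a self-adjoint section $T$ of $\operatorname{End}(\cV)(1)$ such that $F(y)\coloneqq tI-T(\x)$ has determinant $h(y)$.
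\end{enumerate}
The bundle $\cV$ is trivial on each $\lambda_i$. A further real line can be added without changing these data near the given set.
\end{prop}
\begin{proof}
By Lemma \ref{lem:finite}, the given compact set meets the branch curve in finitely many points. Over a small neighborhood of the set, the ramification divisor $R$ of $\nu$ is therefore a finite sum of irreducible curve germs. No germ is invariant under conjugation, since an invariant irreducible germ contains a real arc. Choosing one germ from each conjugate pair gives $R=E+\bar E$. Adding a line only adds new pairs.

Put $\cV\coloneqq\nu_*\cO(E)$. This sheaf is reflexive on a smooth surface, hence locally free. The pairing $f^*g\coloneqq\operatorname{Tr}\bigl(\overline{f(\bar\zeta)}\,g(\zeta)\bigr)$ is perfect in codimension one, because $R$ is the different. So it is perfect everywhere. At a general real point all $d$ preimages are real, and $f^*f$ is the sum of the values of $|f|^2$ there. By continuity and nondegeneracy, the pairing is positive definite at every real point. Let $T$ be multiplication by $t$.

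The pairing shows that $\cV|_{\lambda_i}$ has degree zero. If it were not trivial, it would have a nonzero section $f$ vanishing at a real point. The holomorphic function $f^*f$ on $\lambda_i$ would be zero, so $f$ would vanish at all real points of $\lambda_i$. This is impossible.
\end{proof}

Note that $F(y)\succeq0$ for $y\in\K$. A \emph{contact line} is a real line on $X$ that meets $\K$. We fix a model $(\cV,F)$ for the projections of the finitely many contact lines. All frames of $\cV$ below are orthonormal.

\subsection{Real Lines}
Let $L\subseteq\PP^3$ be any real line. If necessary, add temporarily to the model a real line containing $\pi(L)$. In a global frame over that line, $F$ restricts on $L$ to a Hermitian \emph{linear} pencil $P$. Let $W_L$ be the common kernel of the matrices $P(y)$, $y\in L$. If $W_L\neq0$, then $L\subseteq X$. So for a line meeting $\K$, we have $W_L=0$ unless $L$ is a contact line.

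\begin{lem}\label{lem:line}
Let $L$ be a real line through $y_0\in\K$.
\begin{enumerate}
\item[\rm(i)] If $y\in L$ is not real, then $\ker P(y)=W_L$.
\item[\rm(ii)] Let $y_1\in L\setminus\{y_0\}$ be real and $F(y_1)v_0=0$. Then $v_0^*\,dF_{y_1}(y_0)v_0\ge0$, with equality only if $v_0\in W_L$.
\item[\rm(iii)] Let $L$ be spanned by $y_0$ and a real vector $\delta$, and let $F(y_0+s\delta)v(s)=O(s^2)$ for an analytic section $v(s)$. Then $v^*Fv=-\kappa s^2+O(s^3)$ with $\kappa\ge0$, and $\kappa=0$ only if $v(0)\in W_L$.
\end{enumerate}
\end{lem}
\begin{proof}
All quantities are independent of the frame, so we compute with $P$, using $P(y_0)\succeq0$.

(i) Write $y=y_1+\tau y_0$ with $y_1$ real and $\tau\notin\R$. If $P(y)v_0=0$, then the imaginary part of $v_0^*P(y)v_0$ gives $v_0^*P(y_0)v_0=0$. Hence $P(y_0)v_0=0$ and $P(y_1)v_0=0$.

(ii) The quantity equals $v_0^*P(y_0)v_0$.

(iii) Write $v=v_0+sv_1+\cdots$. Then $P(y_0)v_0=0$ and $P(y_0)v_1+P(\delta)v_0=0$, which gives $\kappa=v_1^*P(y_0)v_1$. If $\kappa=0$, then $P(y_0)v_1=0$ and so $P(\delta)v_0=0$.
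\end{proof}

\subsection{Frames near a Contact Line}\label{sec:frames}
Fix a contact line $\Lambda$. Choose real coordinates $y=(t,x,u)$ with $u\in\C^2$, $e=(1,0,0)$ and $\Lambda=\{t=x=0\}$. For a small linear form $\beta$ in $u$, put
\[
\eps_\beta(y)\coloneqq x-\beta(u),\qquad \lambda_\beta\coloneqq\{\eps_\beta=0\}\subseteq\PP^2 .
\]
Since $H^1(\lambda_0,\cV)=0$, an orthonormal frame $\Phi_0$ over $\lambda_0$ extends to frames $\Phi_\beta$ over $\lambda_\beta$ depending holomorphically on $\beta$. For $\beta\ne\beta'$, define $U(\beta',\beta)$ by $\Phi_\beta=\Phi_{\beta'}U(\beta',\beta)$ at the point $\lambda_\beta\cap\lambda_{\beta'}$. By Hartogs' theorem, $U$ extends holomorphically across $\beta=\beta'$, where it equals $I$.

Replacing $\Phi_\beta$ by $\Phi_\beta U(0,\beta)^{-1}$, we obtain
\begin{equation}\label{eq:U}
U(0,\beta)=U(\beta,0)=I,\quad\text{so that $U-I$ vanishes to second order at the origin.}
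\end{equation}
The pairing of $\Phi_{\bar\beta}$ with $\Phi_\beta$ is constant along $\lambda_\beta$ and equals $I$ at $\lambda_\beta\cap\lambda_0$. Hence $U(\beta',\beta)^*=U(\bar\beta,\bar\beta')$.

On the plane $\eps_\beta=0$, the matrix of $F$ in the frame $\Phi_\beta$ is linear in $(t,u)$. Where $\beta(u)=0$, it agrees with the matrix $tI+P(u)$ for $\beta=0$. So it is the restriction to this plane of
\[
F_\beta(y)\coloneqq tI+P(u)+xN_\beta
\]
for a matrix $N_\beta$, which is holomorphic at $\beta=0$ by Hartogs' theorem and satisfies $N_\beta^*=N_{\bar\beta}$.

With $U=U(\beta',\beta)$, the linear expression $F_{\beta'}(y)U-UF_\beta(y)$ vanishes where $\eps_\beta=\eps_{\beta'}=0$. For $\beta\ne\beta'$ it is thus uniquely of the form $\eps_\beta A-\eps_{\beta'}A'$. Again $A$ and $A'$ extend holomorphically, and we define
\begin{equation}\label{eq:Gamma}
\Gamma(y;\beta',\beta)\coloneqq UF_\beta(y)+\eps_\beta(y)A=F_{\beta'}(y)U+\eps_{\beta'}(y)A'.
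\end{equation}
Uniqueness gives $\Gamma(y;\beta',\beta)^*=\Gamma(\bar y;\bar\beta,\bar\beta')$. Setting $\beta'=0$ gives $A=0$, and setting $\beta=0$ gives $A'=0$. In particular,
\begin{equation}\label{eq:A}
A(0,0)=A'(0,0)=0 .
\end{equation}

Near a point of $\Lambda$, choose a real linear form $\gamma$ with $\gamma(u)\neq0$ and put $b=b(y)\coloneqq(x/\gamma(u))\,\gamma$. Then $\eps_b(y)=0$, so $\Phi_b$ is a local frame of $\cV$ in which $F(y)=F_b(y)$. We use this frame in the next two lemmas.

\begin{lem}\label{lem:contact}
Let $0\ne v_0\in W_\Lambda$ and $\alpha(y)\coloneqq v_0^*F_0(y)v_0$.
\begin{enumerate}
\item[\rm(i)] We have $F=F_0+O(x^2)$ and $v_0^*Fv_0=\alpha+O(x^3)$.
\item[\rm(ii)] The vectors $v_0$ and $N_0v_0$ are independent. Thus $F_0(y)v_0=0$ only for $y\in\Lambda$.
\item[\rm(iii)] The form $\alpha$ is positive on $\K\setminus\Lambda$.
\item[\rm(iv)] If another contact line $\Lambda'$ meets $\Lambda$ at $y_1$, then $v_0\notin W_{\Lambda'}$ in the fiber over $\pi(y_1)$.
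\end{enumerate}
\end{lem}
\begin{proof}
(i) Since $F-F_0=x(N_b-N_0)$, it suffices to show that $v_0^*N_\beta v_0$ has zero differential at $\beta=0$. Take independent $\beta,\beta'$ and $u\ne0$ with $\beta(u)=\beta'(u)$, so that $\beta(u)\neq0$. At $y=(0,s\beta(u),u)$ we have $F_{s\beta'}U=UF_{s\beta}$ with $U=U(s\beta',s\beta)$. As $P(u)v_0=0$ and $v_0^*P(u)=0$, this gives
\[
v_0^*(N_{s\beta'}U-UN_{s\beta})v_0=0 .
\]
By \eqref{eq:U}, $v_0^*(N_{s\beta'}-N_{s\beta})v_0=O(s^2)$, as required.

(ii) Fix $y_0\in\Lambda\cap\K$ and suppose that $N_0v_0=cv_0$, where $c$ is necessarily real. For every real $\delta$ in the plane $t+cx=0$, part (i) gives $F(y_0+s\delta)v_0=O(s^2)$ and $v_0^*F(y_0+s\delta)v_0=O(s^3)$. By Lemma \ref{lem:line}(iii), the whole plane lies in $X$. This contradicts irreducibility.

(iii) Let $y\in\K$. For small $s\ge0$ the matrix $F(y_0+sy)$ is positive semidefinite. So $\alpha(y)\ge0$ by (i), and $\|Fv_0\|^2=O(v_0^*Fv_0)$. If $\alpha(y)=0$, then $\|F(y_0+sy)v_0\|^2=O(s^3)$. Hence $F_0(y)v_0=0$, and $y\in\Lambda$ by (ii).

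(iv) Suppose that $v_0\in W_{\Lambda'}$, and let $\Lambda'$ be spanned by $y_1$ and a real $\delta$. There is a section $v(s)=v_0+sv_1+\cdots$ with $F(y_1+s\delta)v(s)=0$. The first-order term gives $F_0(y_1)v_1+F_0(\delta)v_0=0$, so $\alpha$ vanishes on $\Lambda'$. By (iii), $\Lambda'\cap\K\subseteq\Lambda$, which forces $y_1\in\K$. Pair the second-order term with $v_0$. By (i) this gives $v_0^*F_0(\delta)v_1=0$, that is, $v_1^*F_0(y_1)v_1=0$. As $F_0(y_1)\succeq0$, we get $F_0(\delta)v_0=0$, contradicting (ii).
\end{proof}

\begin{lem}\label{lem:delta}
Let $y_1\in\Lambda$, and write $\eps=\eps_\beta(y)$, $\eps'=\eps_{\beta'}(y)$. Near $(y,\beta',\beta)=(y_1,0,0)$ there are holomorphic matrices $B,B',B''$ such that
\begin{align}
U(\beta',b)U(b,\beta)-U(\beta',\beta)&=\eps B+\eps'B',\label{eq:hol}\\
U(\beta',b)F(y)U(b,\beta)-\Gamma(y;\beta',\beta)&=\eps'B'F_\beta(y)+\eps F_{\beta'}(y)B+\eps\eps'B''.\label{eq:delta}
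\end{align}
At $(y_1,0,0)$ we have $B=B'=0$ and $v_0^*B''v_0=0$ for all $v_0\in W_\Lambda$.
\end{lem}
\begin{proof}
The functions $\eps,\eps'$ have independent differentials. Let $H$ and $\Delta$ be the left sides of \eqref{eq:hol} and \eqref{eq:delta}. Where $\eps=\eps'=0$, the lines $\lambda_\beta,\lambda_{\beta'},\lambda_b$ all pass through $\pi(y)$, so $H=0$. This gives \eqref{eq:hol}. By \eqref{eq:U}, $H$ vanishes to second order at $(y_1,0,0)$, so $B$ and $B'$ vanish there.

By \eqref{eq:Gamma}, $\Delta=HF_\beta=\eps'B'F_\beta$ on $\eps=0$, and $\Delta=F_{\beta'}H=\eps F_{\beta'}B$ on $\eps'=0$. This gives \eqref{eq:delta}.

Now put $\beta=\beta'=0$ and $y=y_1+(0,x,0)$, and multiply \eqref{eq:delta} by $v_0^*$ and $v_0$. The left side is $O(x^3)$ by Lemma \ref{lem:contact}(i). The first two terms on the right are also $O(x^3)$, since $B$, $B'$ and $F_0(y)v_0$ are $O(x)$. Hence $x^2v_0^*B''v_0=O(x^3)$.
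\end{proof}

\section{Selecting the Gram Bases}\label{sec:bases}

This section defines the sheaves whose generators will index the Gram matrices. It then shows that these bases are large enough to represent the linear forms we need.

\subsection{The Bases}
Let $z:Y\to X$ be a resolution of singularities with $Y$ projective. Over the domain of the model, the kernel of $F(z)$ is generically a line. Shrink that domain and blow up finitely many further points of $Y$, so that this kernel extends to a line subbundle of the pullback of $\cV$. We write $v$ for a local generator. Thus $v$ has no zeros and $F(z)v=0$. For each contact line put
\[
Z_\Lambda\coloneqq\{p\in Y\mid z(p)\in\Lambda,\ v(p)\in W_\Lambda\},\qquad Z\coloneqq\bigcup_\Lambda Z_\Lambda .
\]
The sets $Z_\Lambda$ are compact and analytic, and they are pairwise disjoint by Lemma \ref{lem:contact}(iv). Let $z^\perp$ be the rank-three bundle on $Y$ of linear forms in $y$ that vanish at $z$.

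\begin{lem}\label{lem:E}
Near each $p\in Z_\Lambda$ there is a holomorphic $\beta(\zeta)$, vanishing on $Z_\Lambda$ and with $\eps_\beta(z)=0$, that has the following property. Write $v$ in the frame $\Phi_\beta$, and let $\cE\subseteq z^\perp$ be generated by the entries of $F_\beta(\cdot)v$. Then $\eps_\beta\in\cE$. Moreover, $\cE$ does not depend on the choice of such a $\beta$, and $\cE=z^\perp$ at nearby points outside $Z_\Lambda$.
\end{lem}
\begin{proof}
Choose a local lift of $z$ to $\C^4$ and put $a(u)\coloneqq\det(u,u(z))$. The lines near $\lambda_0$ through $\pi(z)$ are given by $\beta=b(z)+sa$ with $s$ small. Write $v=v(\zeta,s)$ in the frame $\Phi_\beta$, so that $F_\beta(z)v=0$.

By Lemma \ref{lem:contact}(ii), there is a holomorphic row vector $r(\zeta,s)$ with $rv=0$ and $rN_\beta v=1$. The linear form $rF_\beta(\cdot)v$ has $t$-coefficient $0$ and $x$-coefficient $1$, and it vanishes at $z$. So it equals $\eps_{b(z)+\sigma a}$ for a holomorphic function $\sigma(\zeta,s)$. If $\zeta\in Z_\Lambda$, then $b(z)=0$ and $v\in W_\Lambda$ for all $s$ by \eqref{eq:U}, so $\sigma(\zeta,s)=0$. The implicit function theorem now solves $s=\sigma(\zeta,s)$ and gives $\beta$.

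Let $\beta'$ be a second choice, with corresponding $v'=U(\beta',\beta)v$ and $\cE'$. By \eqref{eq:Gamma},
\[
F_{\beta'}v'=UF_\beta v+\eps_\beta Av-\eps_{\beta'}A'v .
\]
By \eqref{eq:A}, $\cE'\subseteq\cE+\mathfrak m_p\cE'$, where $\mathfrak m_p$ is the maximal ideal. Nakayama's lemma gives $\cE'\subseteq\cE$, and equality follows by symmetry.

At $p$, the common kernel of the forms in $\cE$ is $\Lambda$. If $\cE\neq z^\perp$ at a nearby point $\zeta$, then the common kernel there is a line $L$ close to $\Lambda$. On $L$ we have $\eps_\beta=0$ and $F_\beta v=0$, so $L\subseteq X$. By Lemma \ref{lem:finite}, $L=\Lambda$. Hence $\beta(\zeta)=0$ and $\zeta\in Z_\Lambda$.
\end{proof}

Setting $\cE\coloneqq z^\perp$ outside $Z$, we obtain a coherent sheaf on $Y$. Let $\Omega\subseteq\PP^3$ be a small conjugation-invariant neighborhood of $\K$. The forms in $\cE$, regarded as functions of $(y,\zeta)$, generate an ideal sheaf $\cI$ on $\Omega\times Y$. Its zero set consists of the points with $y=z(\zeta)$ and the points of the sets $\Lambda\times Z_\Lambda$.

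Near a point of this zero set, define $\hat v(y,\zeta)\in\cV_{\pi(y)}$ as follows.
\begin{itemize}
\item If the point lies outside $\Omega\times Z$, then $\hat v$ has the same coordinates as $v(\zeta)$ in a local frame of $\cV$.
\item If it lies in $\Lambda\times Z_\Lambda$, then $\hat v$ has coordinates $U(b,\beta)v$ in the frame $\Phi_b$.
\end{itemize}
In both cases $F\hat v\in\cI\cV$. In the second case, \eqref{eq:Gamma} gives $F\hat v=U(b,\beta)F_\beta v+\eps_\beta A(b,\beta)v$. So by \eqref{eq:A} and Nakayama's lemma,
\begin{equation}\label{eq:gen}
\text{the entries of $F\hat v$ generate $\cI$ along $\Lambda\times Z_\Lambda$.}
\end{equation}

The class of $\hat v$ modulo $\cI\cV$ is well defined up to a unit. Indeed, in the second case $\hat v=\Phi_\beta v$ on $\eps_\beta=0$. This does not involve $\gamma$, and it is the vector $v(\zeta)$ when $y=z(\zeta)$. Independence of $\beta$ follows from \eqref{eq:hol}. We therefore have a coherent sheaf
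\[
\cW\coloneqq\cO\hat v+\cI\cV
\]
on $\Omega\times Y$, equal to $\cV$ outside the zero set of $\cI$. The generators of $\cI$ and $\cW$ are our Gram bases.

\subsection{Symbols}
\begin{defn}
A \emph{symbol} is a linear form $\ell(y)$ with holomorphic coefficients on an open subset of $Y\times\bar Y$ that lies in both $\cE\cO_{Y\times\bar Y}$ and $\bar\cE\cO_{Y\times\bar Y}$. The coherent sheaf of symbols is denoted by $\cN$.
\end{defn}

Every symbol satisfies $\ell(z)=\ell(\bar z)=0$. Let $\cJ$ be the ideal sheaf on $\Omega\times Y\times\bar Y$ generated by $\cI\bar\cI$ and all $w'^*Fw$ with $w,w'\in\cW$. Near the common zeros of $\cI$ and $\bar\cI$ we have $\cJ=(\hat v^*F\hat v)+\cI\bar\cI$. We need two explicit symbols.

First, consider a point of $Y\times\bar Y$ with neither component in $Z$, at which $z=\bar z$ is close to a real point. Work in an affine chart $\{\psi(\x)=1\}$ with $\psi$ real, and put $D\coloneqq\int_0^1dF_{z+s(\bar z-z)}\,ds$. Define
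\[
\ell^{\pt}(y)\coloneqq v^*D(y-z)v=v^*D(y-\bar z)v .
\]
The two expressions agree because $D(\bar z-z)=F(\bar z)-F(z)$. After homogenization, $\ell^{\pt}$ is a symbol with $\ell^{\pt}(e)=v^*v$. Taylor's formula gives
\begin{equation}\label{eq:kergin}
\hat v^*F(y)\hat v-\ell^{\pt}(y)=(y-\bar z)^{\intercal}G\,(y-z),
\end{equation}
where $G_{ij}$ is one half of the mean of $v^*(\partial_i\partial_jF)v$ over the triangle with vertices $y,z,\bar z$.

Second, near a point of $Z_\Lambda\times\bar Z_\Lambda$ define
\[
\ell^\Lambda(y)\coloneqq v^*\Gamma(y;\bar\beta,\beta)v .
\]
This is a symbol by \eqref{eq:Gamma}, and $\ell^\Lambda(e)=v^*v$ on $Z_\Lambda\times\bar Z_\Lambda$. By \eqref{eq:delta}, $\ell^\Lambda\equiv\hat v^*F\hat v$ modulo $\cI\bar\cI$ near $y\in\Lambda$. Hence both symbols lie in $\cJ$, and both are real near the diagonal.

\begin{prop}\label{prop:member}
After shrinking $\Omega$, there is an algebraic subset $\Sigma\subseteq Y\times\bar Y$, disjoint from the diagonal, such that every symbol lies in $\cJ$ at all points outside $\Omega\times\Sigma$.
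\end{prop}
\begin{proof}
Let $\mathcal B$ be the analytic set of points at which $\cN\not\subseteq\cJ$. Symbols lie in $\cI\cap\bar\cI$, so $\mathcal B$ is contained in the common zero set of $\cI$ and $\bar\cI$.

\emph{Step 1: symbols vanishing at $e$.} Consider a point of $Y\times\bar Y$ that lies in some $Z_\Lambda\times\bar Z_\Lambda$, or has neither component in $Z$. We claim that a symbol $\ell$ with $\ell(e)=0$ lies in $\cI\bar\cI$ there.

Put $\chi(y)\coloneqq\det(y,z,\bar z,e)$. The vectors $z,\bar z,e$ are dependent only where $\pi(z)=\pi(\bar z)$, which is a set of codimension two. By Hartogs' theorem, $\ell=\phi\chi$ with $\phi$ holomorphic. In any affine chart,
\[
\chi=\det(y,z-y,\bar z-y,e)
\]
is a combination of products of a form in $z^\perp$ and a form in $\bar z^\perp$. This proves the claim outside $Z$.

On $Z_\Lambda$, choose $\eps_1\in\cE$ with $\eps_1(e)=1$, and let $a$ be as in the proof of Lemma \ref{lem:E}. Then $\eps_1,\eps_\beta,a$ is a basis of $z^\perp$, and $\cE=\cO\eps_1\oplus\cO\eps_\beta\oplus\mathfrak s a$ for an ideal $\mathfrak s\subseteq\cO_Y$. Up to a unit, $\chi(y)=a(\bar z)\eps_\beta(y)-\eps_\beta(\bar z)a(y)$. So $\phi\,\eps_\beta(\bar z)\in\mathfrak s\cO_{Y\times\bar Y}$.

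The local ring $\cO_{Y\times\bar Y}/(\mathfrak s)$ is flat over $\cO_Y/\mathfrak s$. Its closed fiber is the domain $\cO_{\bar Y}$, in which $\eps_\beta(\bar z)$ becomes the nonzero function $x(\bar z)$. Hence $\eps_\beta(\bar z)$ is a nonzerodivisor modulo $\mathfrak s$ \cite[Corollary to Theorem 22.5]{Mat}, and $\phi\in(\mathfrak s)$. By symmetry and flatness, $\phi\in(\mathfrak s)\cap(\bar{\mathfrak s})=(\mathfrak s\bar{\mathfrak s})$. Since $\mathfrak s z^\perp\subseteq\cE$, the claim follows.

\emph{Step 2: points where $v^*v\ne0$.} If $\ell^{\pt}(e)$ or $\ell^\Lambda(e)$ is a unit, we can subtract a multiple of that symbol and apply Step 1. Therefore $\mathcal B$ misses $\K\times(\text{diagonal})$. Moreover, over $Z_\Lambda\times\bar Z_\Lambda$ it lies above the compact analytic set
\[
\Sigma_\Lambda\coloneqq\{v^*v=0\}\subseteq Z_\Lambda\times\bar Z_\Lambda,
\]
which misses the diagonal.

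\emph{Step 3: the remaining points.} Let $S\subseteq X$ be a finite conjugation-invariant set containing the following points:
\begin{itemize}
\item the points $y$ such that $\pi(y)$ has infinitely many preimages in $Y$;
\item the intersection points of contact lines;
\item the points $y$ of a contact line $\Lambda$ with $\ker P(y)\ne W_\Lambda$, which are finitely many by Lemma \ref{lem:line}(i).
\end{itemize}
Consider a common zero of $\cI$ and $\bar\cI$ with $y\notin S$. If $y$ is on a contact line $\Lambda$, then the point lies over $Z_\Lambda\times\bar Z_\Lambda$ and Step 2 applies. Otherwise $z=y=\bar z$ and neither component is in $Z$. We show that such a point is not in $\mathcal B$.

Over a neighborhood of $\pi(y)$, both $Y$ and $\bar Y$ coincide with $\hat X$. Let $\cR_0\subseteq\cR$ be the stalks of $\cO_{\PP^2}$ and $\nu_*\cO_{\hat X}$ at $\pi(y)$. The $\cR_0$-linear map $f\mapsto v^*f$ from the stalk of $\cV$ to $\cR$ commutes with $t$. Since $t$ generates $\cR$ generically, the map is $\cR$-linear. It is onto because $v^*$ has no zeros, so it is an isomorphism. The vector $v$ generates the kernel of $F(z)$ on $\cV\otimes_{\cR_0}\cR$. Consequently, $v^*v$ generates the annihilator of $t(z)-t(\bar z)$ in $\cR\otimes_{\cR_0}\cR$.

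Let $x_1,x_2$ be affine coordinates on $\PP^2$, and let $\ell$ be a symbol. From $\ell(z)-\ell(\bar z)=0$ we see that $\ell(e)$ annihilates $t(z)-t(\bar z)$ modulo the two functions $x_i(z)-x_i(\bar z)$. So $\ell(e)$ is a combination of $v^*v$ and these two functions. They are the values at $e$ of $\ell^{\pt}$ and of the symbols
\[
(t-t(z))(x_i-x_i(\bar z))-(t-t(\bar z))(x_i-x_i(z))\in\cI\bar\cI .
\]
Subtracting this combination and applying Step 1 gives $\ell\in\cJ$.

Finally, shrink $\Omega$ so that $S\cap\Omega\subseteq\K$. Let $\Sigma$ be the union of the sets $\Sigma_\Lambda$ and the fibers of $\mathcal B$ over $S\cap\K$. It is algebraic by Chow's theorem and misses the diagonal by Step 2.
\end{proof}

\section{Local Certificates}\label{sec:local}

We now construct positive definite certificates near every point of $Y$. For $\eta>0$, the constraint matrix will be
\[
F^\eta\coloneqq F-F(F+\eta\varphi I)^{-1}F=\eta\varphi F(F+\eta\varphi I)^{-1},
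\]
which is analytic near $\K$ and positive semidefinite on $\K$. Since $F\cW\subseteq\cI\cV$, replacing $F$ by $F^\eta$ does not change $\cJ$.

\begin{defn}
A \emph{certificate} for a real symbol $\ell$ at $(y_1,p)\in\K\times Y$ is an identity of germs
\begin{equation}\label{eq:cert}
\ell(y)=\sum_{k,l}(Q_0)_{kl}\,\bar g_kg_l+\sum_{k,l}(Q_1)_{kl}\,w_k^*F^\eta w_l ,
\end{equation}
where $\eta>0$, the $g_k$ generate $\cI$, the $w_k$ generate $\cW$, and $Q_0,Q_1$ are real-analytic Hermitian matrices that are positive definite at $(y_1,p)$. The symbol is \emph{strict} at $p$ if it has a certificate at $(y_1,p)$ for every $y_1\in\K$.
\end{defn}

We record the elementary properties of certificates.
\begin{enumerate}
\item[(a)] The choice of generators is irrelevant. Indeed, let $g=Cg'$ and $g'=C'g$. For small $\delta>0$, replace $Q_0$ by $C^*(Q_0-\delta C'^*C')C+\delta I$. The matrix $Q_1$ is treated in the same way.
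\item[(b)] The number $\eta$ may be decreased. For $\eta'<\eta$ we have $F^\eta-F^{\eta'}=F\Theta F$ with $\Theta\succeq0$, and this term is absorbed into $Q_0$.
\item[(c)] Certificates persist at nearby points and under positive combinations. They also persist when we add a real element of $\cJ$ times a real function that is small at the point.
\item[(d)] Outside the zero set of $\cI$, a certificate exists exactly when $\ell(y_1)>0$ at $p$.
\item[(e)] On the zero set of $\cI$, an identity $\ell=\hat v^*F^\eta\hat v+g^*Qg$ with $Q\succ0$ yields a certificate. The other generators of $\cW$ are $g_k$ times the frame vectors. Giving them a small weight $\delta$ changes $Q$ only by $-\delta\operatorname{tr}(F^\eta)I$.
\end{enumerate}

\begin{prop}\label{prop:local}
Near every $p\in Y$ there is a real symbol that is strict at $p$.
\end{prop}
\begin{proof}
\emph{Case 1: $p\in Z_\Lambda$.} Take $\ell^\Lambda$. At $p$ it equals the form $\alpha$ of Lemma \ref{lem:contact}, which is positive on $\K\setminus\Lambda$. So (d) applies at those points.

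Let $y_1\in\K\cap\Lambda$. By \eqref{eq:gen}, the entries of $g\coloneqq F\hat v$ generate $\cI$. Multiply \eqref{eq:delta}, with $\beta'=\bar\beta$, by $v^*$ and $v$. By the last assertion of Lemma \ref{lem:delta}, we get $\hat v^*F\hat v-\ell^\Lambda=g^*Qg$ with $Q(y_1,p)=0$. We may take $Q$ Hermitian. Hence
\[
\ell^\Lambda=\hat v^*F^\eta\hat v+g^*\bigl((F+\eta\varphi I)^{-1}-Q\bigr)g ,
\]
and (e) applies.

\emph{Case 2: $p\notin Z$ and $z(p)$ is not real.} Let $L$ be the real line through $z(p)$ and its conjugate. If $L$ met $\K$, then Lemma \ref{lem:line}(i) would show that $L$ is a contact line and $p\in Z_L$. So $L$ misses $\K$. It also misses the interior of $\bC$, since $\bC$ contains no line. Some real linear form therefore vanishes on $L$ and is positive on $\bC\setminus\{0\}$. Since $z$ and $\bar z$ are independent near $p$, this form extends to a real symbol. It is strict by (d).

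\emph{Case 3: $p\notin Z$ and $y_1\coloneqq z(p)$ is real.} Put $v_0\coloneqq v(p)$. At $p$, the symbol $\ell^{\pt}$ equals $v_0^*dF_{y_1}(\cdot)v_0$. This form is positive on $\K\setminus\{y_1\}$ by Lemma \ref{lem:line}(ii), because $p\notin Z$. If $y_1\notin\K$, we are done by (d).

Let $y_1\in\K$. In the affine chart, the three entries of $g\coloneqq y-z$ generate $\cI$. Write $F\hat v=Jg$, so that $J\delta=dF_{y_1}(\delta)v_0$ at $(y_1,p)$. By \eqref{eq:kergin},
\[
\ell^{\pt}=\hat v^*F^\eta\hat v+g^*Q^\eta g,\qquad Q^\eta\coloneqq J^*(F+\eta\varphi I)^{-1}J-G .
\]
Evaluate at $(y_1,p)$ and fix a real $\delta\ne0$. The number $\delta^\intercal Q^\eta\delta$ is nondecreasing as $\eta$ decreases to $0$. If $J\delta$ is not in the range of $F(y_1)$, it tends to $+\infty$. Otherwise write $J\delta=-F(y_1)v_1$. The limit is then
\[
v_1^*F(y_1)v_1-\delta^\intercal G\delta ,
\]
which is the number $\kappa$ of Lemma \ref{lem:line}(iii) for $v(s)=v_0+sv_1$. It is positive because $p\notin Z$. By compactness of the unit sphere, the real part of $Q^\eta(y_1,p)$ is positive definite for some $\eta$.

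Let $iA$ be the imaginary part of this matrix, with $A$ real and skew-symmetric. Then
\[
g^*(iA)g=i(z-\bar z)^\intercal A(y-z)
\]
is affine in $y$. It is a real symbol and vanishes at $p$. By (d) and (e), $\ell^{\pt}-g^*(iA)g$ is strict at $p$.
\end{proof}

\section{Gluing the Certificates}\label{sec:glue}

This section turns the local certificates into a single LMI. Embed $Y$ in some $\PP^m$ with homogeneous coordinates $\zeta$. As in the matrix setting of \cite{MWG}, local positivity alone does not suffice. The following example shows what has to be excluded.

\begin{exmp}
Replace $Y$ by two non-orthogonal points of $\PP^1$. Consider the family of biforms whose values on $Y\times\bar Y$ form the matrix
\[
\begin{bmatrix}\theta^2&\theta\\ \theta&\theta^2\end{bmatrix},\qquad\theta\in\R .
\]
The family is a square at each of the two points. However, for every $N$, its product with $\|\zeta\|^{2N}$ is indefinite for small $\theta\ne0$. The reason is that the off-diagonal entry is not in the ideal $(\theta^2)$. A multiplier that vanishes off the diagonal removes the problem.
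\end{exmp}

\begin{prop}\label{prop:global}
There is a real linear form $\ell(y)$, whose coefficients are biforms of a common degree, that is a strict symbol at every $p\in Y$ and lies in $\cJ$ at every point of $\K\times Y\times\bar Y$.
\end{prop}
\begin{proof}
For large $k$, the sheaf $\cN(k,k)$ is generated by global sections $\ell_1,\dots,\ell_r$. It is stable under conjugation, so we may take them real. By Proposition \ref{prop:member}, they lie in $\cJ$ along $\K\times(\text{diagonal})$. Let
\[
O\coloneqq\Bigl\{(p,a)\in Y\times\R^r\Bigm|\textstyle\sum_ia_i\ell_i\text{ is strict at }p\Bigr\}.
\]
By (a), (b), (c) and compactness of $\K$, the set $O$ is open with convex fibers. By (c), strictness of $\sum_i\phi_i\ell_i$ at $p$ depends only on the values $\phi_i(p)$ of the real-analytic coefficients. So the fibers are nonempty by Proposition \ref{prop:local}. Lemma \ref{lem:select} and clearing denominators give a global real symbol $\ell'$ that is strict everywhere.

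Let biforms $f_j$ of a common degree cut out the set $\Sigma$ of Proposition \ref{prop:member}. Put $\mu\coloneqq\sum_j f_j\tilde f_j$, where $\tilde f_j$ is the biform that takes the conjugate values of $f_j$ on the diagonal. Then $\mu$ is real, positive on the diagonal, and zero on $\Sigma$. In particular, $\mu$ vanishes on the zero set of the coherent ideal $(\cJ:\ell')$. By the analytic Nullstellensatz and compactness, $\ell\coloneqq\mu^N\ell'$ lies in $\cJ$ on $\K\times Y\times\bar Y$ for large $N$. It is still strict.
\end{proof}

\begin{prop}\label{prop:sos}
For this $\ell$ there is $N$ such that, for every $y\in\K$, the biform $\|\zeta\|^{2N}\ell(y)$ is on $Y$ a sum of squared moduli of forms in $\zeta$.
\end{prop}
\begin{proof}
By compactness it suffices to treat $y\in\K$ near a given $y_1\in\K$. By (b) and compactness of $Y$, a single $\eta$ serves for all certificates at $\{y_1\}\times Y$. Fix a frame of $\cV$ near $\pi(y_1)$.

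By the Grauert--Remmert theorem, for large $k$ the sheaves $\cI(k)$ and $\cW(k)$ are generated near $\{y_1\}\times Y$ by finitely many sections $g_i$ and $w_i$. Their entries are forms in $\zeta$ with coefficients analytic in $y$. Sending $Q=(Q_0,Q_1)$ to the right side of \eqref{eq:cert} defines a surjection onto $\cJ$ from a direct sum of copies of $\cO(-k,-k)$. Let $\mathcal S$ be its kernel.

Apply the same theorem to $\mathcal S$ on $\Omega\times(Y\times\bar Y)$. Since $\ell$ is a section of a twist of $\cJ$, for large $N$ the vanishing of $H^1$ gives a global pair $Q^{(0)}$ that represents $\|\zeta\|^{2N}\ell$. We also obtain global pairs $Q^{(1)},\dots,Q^{(r)}$ that generate the corresponding twist of $\mathcal S$. All these pairs are matrices of biforms with coefficients analytic in $y$. Taking Hermitian and anti-Hermitian parts, we may assume that they are Hermitian.

By (a), each $p\in Y$ has a local certificate in the generators $g_i,w_i$. It differs from $Q^{(0)}$ by a germ of $\mathcal S$. Hence there is $a\in\R^r$ such that $Q^{(0)}+\sum_ja_jQ^{(j)}$ is positive definite at $(y_1,p)$. The set of such $(p,a)$ is open with convex fibers. By Lemma \ref{lem:select}, after increasing $N$, there is a global pair $(Q_0,Q_1)$ that represents $\|\zeta\|^{2N}\ell$ and is positive definite on $\{y_1\}\times Y$.

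By Corollary \ref{cor:CD}, after increasing $N$ once more, $Q_0=A_0^*A_0$ and $Q_1=A_1^*A_1$ on $Y$ for every real $y$ near $y_1$. Thus
\[
\|\zeta\|^{2N}\ell(y)=\sum_j\Bigl|\sum_i(A_0)_{ji}g_i\Bigr|^2+\sum_j\Bigl(\sum_i(A_1)_{ji}w_i\Bigr)^*F^\eta(y)\Bigl(\sum_i(A_1)_{ji}w_i\Bigr).
\]
For $y\in\K$ we have $F^\eta(y)\succeq0$, which proves the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be the degree of the biforms $\|\zeta\|^{2N}\ell(y)$, and let $f$ be a column vector that lists a basis of $H^0(Y,\cO(k))$. The products $\bar f_if_j$ are linearly independent. So there is a unique Hermitian matrix $M(y)$, linear in $y\in\R^4$, with
\[
\|\zeta\|^{2N}\ell(y)=f^*M(y)f .
\]
By Proposition \ref{prop:sos} and uniqueness, $M(y)\succeq0$ on $\partial\bC$. The pointed cone $\bC$ is the convex hull of its boundary, so $M(y)\succeq0$ on $\bC$.

For every $p\in Y$, the linear form $y\mapsto f(p)^*M(y)f(p)$ is nonnegative on $\bC$, and it is nonzero by (d). Hence it is positive at the interior point $e$. A point outside $\bC$ has the form $y-se$ with $y\in\partial\bC$ and $s>0$. Choose $p$ with $z(p)=[y]$, or any $p$ if $y=0$. Since $\ell(z)=0$,
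\[
f(p)^*M(y-se)f(p)=-s\,f(p)^*M(e)f(p)<0 .
\]
Therefore $\bC=\{y\mid M(y)\succeq0\}$. The real symmetric pencil $\left[\begin{smallmatrix}\operatorname{Re}M&-\operatorname{Im}M\\ \operatorname{Im}M&\operatorname{Re}M\end{smallmatrix}\right]$ defines the same cone.
\end{proof}

\begin{cor}
Let $h$ be any hyperbolic polynomial in four variables with respect to $e$. There are a real symmetric linear pencil $M$ with $M(e)\succ0$ and a hyperbolic polynomial $q$, whose cone contains that of $h$, such that $\det M=qh$.
\end{cor}
\begin{proof}
For each irreducible factor of $h$, take a pencil from Theorem \ref{thm:main} and restrict it to the range of its value at $e$. Its determinant vanishes on the boundary of the cone of that factor, so it is divisible by the factor. Take the direct sum over all factors, counted with multiplicity. This pencil is positive definite on the interior of $\bC$, so $q$ has no zeros there.
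\end{proof}

\section{Conclusions}\label{sec:concl}

Every hyperbolicity cone in $\R^4$ is spectrahedral. In affine terms, the rigidly convex subsets of $\R^3$ in the sense of \cite{HV} are exactly the spectrahedra with nonempty interior. It also follows that every four-dimensional section through the interior of any hyperbolicity cone is spectrahedral, including all such sections of the counterexamples in \cite{OAI}.

The proof relies on the dimension in several places, most visibly in Proposition \ref{prop:model}, where the ramification divisor splits and reflexive sheaves are locally free. It makes no claim for five or more variables. It also gives no bound on the size of the pencil.

\end{document}
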